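\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\II}{\mathrm{II}}
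\newcommand{\ev}{\mathrm{ev}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Hyperbolic rank rigidity without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete Riemannian manifolds in which every geodesic carries a parallel eigenfield of the Jacobi operator with eigenvalue $-1$. Assuming only that the geodesic flow is nonwandering, which is automatic in finite volume, we prove that such a manifold is locally symmetric of rank one. No bound and no sign is imposed on the curvature. As an application, in pinched negative curvature a Lyapunov exponent of a fully supported ergodic measure can reach one of the bounds given by the curvature only if the manifold is locally symmetric.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statements of main results}

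\emph{Lyapunov exponents} link the entropy of a geodesic flow to the curvature of the underlying manifold. Let $X$ be a complete Riemannian manifold with $-b^2\le K\le -a^2<0$, and let $\mu$ be a probability measure on $T^1X$ invariant under the geodesic flow $(g^t)$. The link consists of two estimates on the positive exponents $\lambda_j$:
\begin{equation}\label{eq:two}
h_\mu(g)\le \int\sum_{\lambda_j>0}\lambda_j\dim E_j\,d\mu
\qquad\text{and}\qquad a\le\lambda_j\le b .
\end{equation}
The first is Ruelle's inequality \cite{Rue}. Riquelme \cite{Riq} proved it for noncompact $X$ with bounded derivatives of the curvature, and showed that equality holds exactly when the volume is finite and $\mu$ is the Liouville measure. The second comes from Rauch's theorem. Its equality case, for a measure of full support, leads to a geometric problem which makes sense on any manifold.

Let $R_v=R(\cdot,v)v$ be the Jacobi operator. We say that $X$ has \emph{higher hyperbolic rank} if along every unit speed geodesic $\gamma$ there is a nonzero parallel field $w$ with $R_{\dot\gamma}w=-w$. The symmetric spaces of negative curvature have this property, after rescaling. The problem is whether there are other examples. It is the hyperbolic counterpart of the rank rigidity theorem of Ballmann \cite{Bal} and Burns--Spatzier \cite{BS}.

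Hamenst\"adt \cite{Ham} showed that there are no other closed examples with $K\le -1$, and Connell \cite{Con1} related her theorem to minimal Lyapunov exponents. Constantine \cite{Cst} treated closed rank one manifolds of nonpositive curvature which are odd-dimensional or strongly pinched. Connell, Nguyen and Spatzier \cite{CNS} treated closed manifolds with $-1\le K\le-1/4$, conjectured that $K\ge-1$ is enough, and obtained local results in \cite{CNS2}. The conjecture for closed manifolds with no curvature hypothesis at all is stated in \cite{Ngu}. To our knowledge it was only known in dimension three, by work of Lin \cite{Lin}, which also covers finite volume. Some global hypothesis is needed, since there are nonsymmetric examples of infinite volume (see \cite{Con2} and the introduction of \cite{CNS}).

We prove the general conjecture, and we replace compactness by recurrence. All manifolds are connected and all metrics are $C^\infty$.

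\begin{theorem}\label{thm1}
Let $X$ be a complete Riemannian manifold of dimension at least $2$ such that every unit vector is nonwandering for the geodesic flow; for instance, let $X$ have finite volume. If $X$ has higher hyperbolic rank, then it is a locally symmetric space of rank one and negative curvature.
\end{theorem}

Here $-1$ need not be an extremal value of the curvature. A priori the curvature may be unbounded, and $X$ may have conjugate points. So comparison theorems, the Anosov property and the boundary at infinity are all unavailable.

The proof has three parts. First, each geodesic lies in a totally geodesic hyperbolic plane, and the variations of this plane carry a three-dimensional space of skew forms. Rotating a geodesic inside the plane joins one of these forms to its negative. This forces a Maslov class and certain signatures to vanish, and yields a weak form of hyperbolicity (Corollary \ref{cor:hyp}). Second, as in the work of Benoist, Foulon and Labourie \cite{BFL}, Gromov's open-dense theorem produces a simple Lie algebra, and this leaves only two possibilities for the skew forms (Proposition \ref{prop:model}). Third, the metric along each plane is governed by a holomorphic map. We show that this map is constant, except in a six-dimensional case modelled on $G_2$, which we exclude by projective geometry.

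Theorem \ref{thm1} settles the equality case of the second estimate in \eqref{eq:two}. Neither finite volume nor bounds on the derivatives of the curvature are required.

\begin{theorem}\label{thm2}
Let $X$ be a complete Riemannian manifold with $-b^2\le K\le-a^2<0$, and let $\mu$ be an ergodic $(g^t)$-invariant probability measure of full support in $T^1X$. If $a$ or $b$ is a Lyapunov exponent of $\mu$, then $X$ is locally symmetric.
\end{theorem}

Together with \cite{Riq}, this shows that the two estimates in \eqref{eq:two} can be simultaneously sharp only on a locally symmetric space.

\begin{corollary}\label{cor1}
Let $X$ be a complete Riemannian manifold with $-b^2\le K\le-a^2<0$ and uniformly bounded derivatives of the sectional curvature. Suppose that $X$ is not locally symmetric. If $\mu$ gives equality in Ruelle's inequality, then all its positive Lyapunov exponents lie in the open interval $(a,b)$.
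\end{corollary}

\subsection{Structure of the paper}
Section 2 collects three tools which do not involve geodesics. In Section 3 we construct the hyperbolic planes and establish hyperbolicity. In Section 4 we classify the possible local structures and prove the results stated above.

\section{Recurrence and invariant structures}

\subsection{Recurrence}
Let $(g^t)$ be a smooth flow on a manifold $F$. A point is \emph{recurrent} if it is so in both time directions. Assume that recurrent points are dense. By Baire's theorem this holds for nonwandering flows. It passes to open invariant subsets, and to extensions by compact groups, where every lift of a recurrent point is recurrent.

To \emph{shrink} $F$ means to replace it by a nonempty open invariant subset. By shrinking, any bounded, invariant, semicontinuous function with integer values can be made constant. A function $f$ has \emph{weight} $j$ if $f\circ g^t=e^{jt}f$. We use the same word for sections of bundles to which the flow lifts.

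\begin{lemma}\label{lem:rec}
\begin{enumerate}
\item[(i)] If $f$ is continuous at a recurrent point $p$, then $f(g^tp)$ is not strictly monotone on $[0,\infty)$. A continuous function of nonzero weight vanishes.
\item[(ii)] Let $(a_t)$ be a one-parameter group of linear maps, diagonalizable over $\R$, and let $I$ be a continuous map from $F$ to a Grassmannian with $I(g^tp)=a_tI(p)$. Then every $I(p)$ is invariant under $(a_t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate. In (ii), $a_tI(p)$ converges to an invariant subspace as $t\to\infty$. If $p$ is recurrent the limit is $I(p)$, and we conclude by density.
\end{proof}

\subsection{Graded algebras with involution}
The next lemma will be our substitute for the stable and unstable bundles.

\begin{lemma}\label{lem:alg}
Let $\cA=\bigoplus_{j\in\Z}\cA_j$ be a finite-dimensional graded real algebra with unit, and let $*$ be an anti-involution preserving degrees. Let $n_\pm\in\cA_{\pm1}$ be self-adjoint, and let $\mathcal U$ be a finite-dimensional $\cA$-module on which $A=n_++n_-$ has no real eigenvalue. Then there is $\mathbf b\in\cA_0$ with $\mathbf b^*=-\mathbf b$, such that $\mathbf b^3-\mathbf b$ is nilpotent and $\mathbf b$ is invertible on $\mathcal U$.
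\end{lemma}
\begin{proof}
The grading is given by a derivation, which preserves the radical and each simple factor of the quotient. A solution in the quotient can be lifted to $\cA_0$ and antisymmetrized. So we may assume that $\cA$ is semisimple.

Put $\mathbf b=0$ in the simple factors in which $A$ has a real eigenvalue. These act trivially on $\mathcal U$. The other factors are permuted by $*$. If two of them are exchanged, put $\mathbf b=1$ in one and $\mathbf b=-1$ in the other.

There remains a factor $\mathrm{End}_{\mathbb D}(U)$ preserved by $*$, where $\mathbb D=\R,\C$ or $\mathbb H$. Here $*$ is the adjoint for a nondegenerate form $\la\cdot,\cdot\ra$ which is symmetric, skew, Hermitian or skew-Hermitian. Such forms are classified by their rank and, in some cases, a signature \cite{Sch}. The grading is $\mathrm{ad}\,h$ for a unique traceless $h$. This element is diagonalizable, its eigenvalues are real and differ by integers, and $h^*=-h$. Thus its eigenspaces $U_\lambda$ and $U_{-\lambda}$ are dual.

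The invertible operator $A$ shifts the eigenvalues of $h$ by $\pm1$. It therefore exchanges two complementary subspaces, and $\dim_{\mathbb D}U$ is even. The forms $\la(\cos\theta+A\sin\theta)\,\cdot,\cdot\ra$ are nondegenerate and join $\la\cdot,\cdot\ra$ to its negative, so the signature, if there is one, is zero. Both properties pass to $U_0$. Hence $U_0=U_0^+\oplus U_0^-$ with $U_0^\pm$ isotropic. Put $\mathbf b=\pm1$ on $U_0^\pm\oplus\bigoplus_{\pm\lambda>0}U_\lambda$.
\end{proof}

\subsection{Rigid geometric structures}
We use the following form of the open-dense theorem (see \cite[\S3]{Gro} and \cite{Ben}).

\begin{theorem}[Gromov]\label{thm:gromov}
Let $\sigma$ be a smooth geometric structure of algebraic type which includes a pseudo-Riemannian metric. Suppose that every smooth function which is invariant under the local isometries of $\sigma$, and is defined on an open set invariant under them, is locally constant. Then, on an open dense invariant set, the germs of Killing fields of $\sigma$ form a locally constant sheaf of finite-dimensional transitive Lie algebras.
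\end{theorem}

\section{Geodesic flow and hyperbolic planes}

\subsection{Basic concepts}
Let $X$ be complete, of dimension $n\ge3$, with nonwandering geodesic flow. Our sign convention is $K(v,w)=\la R(w,v)v,w\ra$. Put
$$\hR(y_1,y_2)y_3=R(y_1,y_2)y_3+\la y_2,y_3\ra y_1-\la y_1,y_3\ra y_2 ,$$
so that $\hR_v=R_v+1$ on $v^\perp$. For $v\in T^1X$, let $E(v)\subset v^\perp$ consist of the vectors whose parallel translates along the geodesic $\gamma$ of $v$ stay in $\ker\hR_{\dot\gamma}$. Put $L(v)=\R v\oplus E(v)$ and $N(v)=L(v)^\perp$. A prime denotes the covariant derivative along $\gamma$. Theorem \ref{thm1} will follow from a local statement.

\begin{theorem}\label{thm:local}
Let $\cO\subset T^1X$ be a nonempty open invariant set on which $E\neq0$. Then $\cO$ contains a vector along whose geodesic the Jacobi operator is parallel.
\end{theorem}

The proof occupies this section and most of the next one. Shrink $\cO$ so that $k=\dim E$ is constant. Then $E$ is smooth, as in \cite{CNS}. Indeed, it is locally the kernel of $\int_{-T}^T\hR_{g^tv}^2\,dt$, written in a parallel frame, for a fixed large $T$. Let $F$ be the bundle of frames $p=(v,w_1,\dots,w_k)$, where $v\in\cO$ and $(w_i)$ is an orthonormal basis of $E(v)$. The flow lifts to $F$ by parallel transport, and recurrent frames are dense.

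For $\eta\in T_v\cO$ and $w\in E(v)$, let $\II(\eta)w$ be the $N$-component of $\nabla_\eta w$, where $w$ is extended to a section of $E$. Write $y^H$ and $y^V$ for the horizontal and vertical lifts of $y\perp v$. For $u,w\in E(v)$, extended by parallel transport, put
$$\alpha(u,w)=\II(u^V)w,\qquad \rho(u,w)=\hR(v,u)w .$$

\begin{lemma}\label{lem:id}
The tensors $\alpha=\alpha(u,w)$ and $\rho=\rho(u,w)$ are skew in $u,w$ and take values in $N$. Moreover $\alpha'$ is a Jacobi field, and
$$\hR(w,u)v=2\rho,\qquad \hR_v\alpha=-3\rho,\qquad \II(u^H)w=-\alpha',\qquad \alpha''=\alpha-\rho .$$
\end{lemma}
\begin{proof}
Differentiating $\hR(w,v)v=0$ along $y^V$ gives
\begin{equation}\label{eq:vert}
\hR_v\,\II(y^V)w+\hR(w,y)v+\hR(w,v)y=0 .
\end{equation}
The inner product with $w$ gives $\la\hR(v,w)w,y\ra=0$ for all $y\perp v$, and the same holds for $y=v$. So $\hR(v,w)w=0$ and $\rho$ is skew. The Bianchi identity gives the first formula. Then \eqref{eq:vert} with $y=u$ gives the second, and hence $\rho\in N$.

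If $\eta_t$ is the orbit in $T\cO$ given by a Jacobi field $J$, then $(\II(\eta_t)w)'$ is the $N$-component of $R(\dot\gamma,J)w$. Take $J=fu$ with $f''=f$. We get $(f\,\II(u^H)w+f'\alpha)'=f\rho$ for all such $f$, which is equivalent to the last two formulas. When $u=w$, the functions $|\alpha\pm\alpha'|^2$ have weight $\pm2$. So $\alpha(w,w)=0$.

Finally, extend $u,w$ to local sections of $E$ which are parallel along the flow. The flow multiplies $u^H+u^V$ by $e^t$ and $w^H-w^V$ by $e^{-t}$. Their bracket is invariant, so it projects to a Jacobi field. The $N$-component of this field is $\II(u^H+u^V)w-\II(w^H-w^V)u=-2\alpha'$.
\end{proof}

\subsection{Hyperbolic planes and their variations}\label{ss:planes}
Let $\cP$ be the manifold of pairs $(v,w)$ with $v\in\cO$, $w\in E(v)$ and $|w|=1$. Objects on $\cP$ are pulled back to $F$ by setting $w=w_1$.

Since $\II(w^H)w=\II(w^V)w=0$, three natural vector fields are tangent to $\cP$: parallel transport along $v$, parallel transport along $w$, and rotation of $(v,w)$ in its plane. Since $\hR(v,w)v=\hR(v,w)w=0$, they have the same brackets as on the frame bundle of $\mathbb H^2$. So the leaf through $(v,w)$ defines a totally geodesic isometric immersion of a connected neighbourhood $\Sigma\subset\mathbb H^2$ of a geodesic, which extends $\gamma$ and is tangent to $w$. We regard $\mathbb H^2$ as the hyperboloid in $\R^{1,2}=\Span(x,v,w)$, where $x$ is the footpoint, and we put $x(t)=x\cosh t+v\sinh t$.

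Let $\cS$ be the space of normal fields on $\Sigma$ obtained by varying the leaf. The map $s\mapsto(s,\nabla_vs,\nabla_ws)$ identifies it with a complement to the leaf in $T\cP$, so $\dim\cS=2(n-2)+k-1$. The fields vanishing along $\gamma$ form a subspace $\cK$, identified with $E\cap w^\perp$ by $s\mapsto\nabla_ws$. The quotient $\cJ=\cS/\cK$ is the space of Jacobi fields along $\gamma$ orthogonal to $v$ and $w$. These spaces do not change along an orbit, which lifts the flow to the corresponding bundles.

Every $s\in\cS$ is a Jacobi field along every geodesic of $\Sigma$. So for $s_1,s_2\in\cS$, the form $u\mapsto\la\nabla_us_1,s_2\ra-\la s_1,\nabla_us_2\ra$ is dual to a Killing field of $\Sigma$. Hence there is a linear map $\beta\mapsto\omega_\beta$ from $\fs=\Lambda^2\R^{1,2}\simeq\mathfrak{sl}_2(\R)$ to the skew forms on $\cS$, such that
\begin{equation}\label{eq:net}
\omega_{y\wedge u}(s_1,s_2)=\la\nabla_us_1,s_2\ra-\la s_1,\nabla_us_2\ra\qquad(y\in\Sigma,\ u\in T_y\Sigma).
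\end{equation}
Put $\omega_0=\omega_{x\wedge v}$ and write $\omega_{x(t)\wedge w}=e^t\omega_++e^{-t}\omega_-$. The form $\omega_0$ has kernel $\cK$ and induces the usual symplectic form on $\cJ$. The forms $\omega_\pm$ have weight $\pm1$.

\begin{lemma}\label{lem:corank}
After shrinking, $\dim\ker\omega_\beta=k-1$ for every non-null $\beta\in\fs\otimes\C$.
\end{lemma}
\begin{proof}
This holds for real $\beta$ near $x\wedge v$, since these come from nearby points of the leaf. So $k-1$ is the generic corank. The corank is larger exactly on the common zero set of the coordinates of $\omega_\beta^{\wedge(n-2)}$. Let $I$ be the span of these polynomials in $\beta$, and shrink $\cP$ so that $\dim I$ is constant. By Lemma \ref{lem:rec}, $I$ is invariant under the translations of $\mathbb H^2$ along $\gamma$. The same is true for nearby geodesics of $\Sigma$, so $I$ is invariant under $\fs$. Its zero set is an invariant cone not containing $x\wedge v$. It is therefore contained in the null cone.
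\end{proof}

We will apply this to
$$\beta(t,\theta)=\cos\theta\;x\wedge v+\sin\theta\;x(t)\wedge w .$$
Let $\Lambda(t)=\{s\in\cS:s(x(t))=0\}$. This space has dimension $n+k-3$, so it is a maximal isotropic subspace for every $\omega_{\beta(t,\theta)}$. In particular
\begin{equation}\label{eq:ker}
\ker\omega_{\beta(t,\theta)}\subset\Lambda(t).
\end{equation}

\subsection{Hyperbolicity}
The next proposition plays the role of the absence of conjugate points. We refer to \cite{Arn} for the Maslov index.

\begin{proposition}\label{prop:maslov}
Let $\cE\subset\cJ$ be a continuous invariant Lagrangian subbundle over an open invariant subset of $F$. Then no nonzero Jacobi field in $\cE$ has a zero.
\end{proposition}
\begin{proof}
Fix $p$. Let $\mathcal X$ be the set of pairs $(t,\Lambda)$, where $\Lambda\subset\cS$ has dimension $n+k-3$ and is isotropic for $\omega_0$ and $\omega_{x(t)\wedge w}$. By Lemma \ref{lem:corank}, the spaces $\cS/\ker\omega_{\beta(t,\theta)}$ form a symplectic vector bundle over $\R\times[0,\pi]$, which we trivialize. A loop in $\mathcal X$ then has a Maslov index for each $\theta$, and this index is independent of $\theta$. At $\theta=0$ and $\theta=\pi$ the forms are $\omega_0$ and $-\omega_0$. So the index is zero.

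Choose a unitary structure on $\cJ$. We have shown that the map $\mathcal X\to S^1$ given by $\det^2(\Lambda/\cK)$ lifts to a continuous real function. Both $\mathcal X$ and this map are semialgebraic in the variables $(e^t,\Lambda)$. Hence the preimages of $S^1\setminus\{1\}$ and $S^1\setminus\{-1\}$ have finitely many components. The lift varies by at most $2\pi$ on each of them, so it is bounded.

The path $\Lambda(t)/\cK$ crosses any fixed Lagrangian at isolated times and always with the same sign, since the crossing form is $|s'(t)|^2$. Up to a bounded error, the number of crossings is the variation of the lift divided by $2\pi$. Thus this path meets $\cE(p)$ only finitely many times, for every $p$.

Suppose that there is a crossing at some $p$, at time $0$. The Maslov index over a short time interval is then nonzero, and it stays so for all nearby frames. A nearby recurrent frame therefore has infinitely many crossings, a contradiction.
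\end{proof}

\begin{proposition}\label{prop:split}
After shrinking $F$, we have $\cJ=\cE^+\oplus\cE^-$ for two smooth invariant Lagrangian subbundles $\cE^\pm$.
\end{proposition}
\begin{proof}
We first embed $\cJ$ in $\cS$. For $u\in E\cap w^\perp$ and $\alpha=\alpha(u,w)$, put
$$\kappa_u(s)=\la\nabla_ws,u\ra-\tfrac12\big(\la\alpha,s'\ra-\la\alpha',s\ra\big).$$
By Lemma \ref{lem:id}, the derivative of the first term along $\gamma$ is $\la R(v,s)w,u\ra=2\la\rho,s\ra$, and that of the bracket is $-\la R_v\alpha+\alpha'',s\ra=4\la\rho,s\ra$. So $\kappa_u$ is invariant. We identify $\cJ$ with $\bigcap_u\ker\kappa_u$, and obtain an invariant splitting $\cS=\cK\oplus\cJ$.

Define $n_\pm:\cJ\to\cJ$ and $c_\pm:\cK\to\cJ$ by
$$\omega_\pm(j,j_1)=\omega_0(n_\pm j,j_1),\qquad\omega_\pm(u,j_1)=\omega_0(c_\pm u,j_1)\qquad(j,j_1\in\cJ,\ u\in\cK).$$
These maps have weight $\pm1$, and $n_\pm$ is self-adjoint for $\omega_0$. Let $\cA$ be the unital algebra generated by $n_\pm$, and let $\cM=\cA(c_+\cK+c_-\cK)$. Shrink $F$ so that $\cM$ has constant rank, and so does the space of linear relations among the words in $n_\pm$ of length at most $(\dim\cJ)^2$. These relations define $\cA$. By Lemma \ref{lem:rec} they are spanned by homogeneous ones, so $\cA$ is graded by weight. The symplectic orthogonal $\cM^\perp$ is an $\cA$-module.

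We claim that $n_++n_-$ has no real eigenvalue on $\cM^\perp$. First note that
\begin{equation}\label{eq:kerM}
\ker\omega_\beta\subset\cK\oplus\cM\qquad\text{for real non-null }\beta .
\end{equation}
Indeed, if $u+j$ is in the kernel of $\omega_0+\epsilon_+\omega_++\epsilon_-\omega_-$, then
$$(1+\epsilon_+n_++\epsilon_-n_-)j=-(\epsilon_+c_++\epsilon_-c_-)u .$$
For small $\epsilon_\pm$ this gives $j\in\cM$, and \eqref{eq:kerM} follows by Lemma \ref{lem:corank} and analytic continuation.

Now a real eigenvector $j\in\cM^\perp$ lies in $\ker\omega_{\beta(0,\theta)}$ for some $\theta$. Extend it to a smooth family $j_t\in\ker\omega_{\beta(t,\theta)}$, and let $\dot\jmath$ be the derivative at $t=0$. By \eqref{eq:ker} we have $j_t(x(t))=0$, so $\dot\jmath(x)=-\nabla_vj$ and $\omega_0(j,\dot\jmath)=-|\nabla_vj|^2$. By \eqref{eq:kerM} this number is zero. Hence $j\in\cK\cap\cJ=0$, which proves the claim.

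Apply Lemma \ref{lem:alg} at one frame $p$, with $\mathcal U=\cM^\perp$. Write $\mathbf b$ as a skew noncommutative polynomial of weight zero in $n_\pm$. The same polynomial defines a smooth invariant skew endomorphism of $\cJ$ over all of $F$. Shrink $F$ to the saturation of a small neighbourhood of $p$. Grouping the eigenvalues of $\mathbf b$ near $1$, $-1$ and $0$ gives a smooth invariant splitting $\cJ=\cJ^+\oplus\cJ^-\oplus\cJ^0$. The bundles $\cJ^\pm$ are isotropic and orthogonal to $\cJ^0$. The projection onto $\cJ^0$ is self-adjoint and kills $\cM^\perp$, so $\cJ^0\subset\cM$.

It follows that the symplectic bundle $\cJ^0$ is spanned by smooth sections of integer weight. By Lemma \ref{lem:rec}, two such sections are orthogonal unless their weights are opposite. So $\cJ^0$ is the direct sum of its weight subbundles. After shrinking, the symplectic Gram--Schmidt process gives an invariant Darboux basis $(e_i,f_i)$ of the part of weight zero. Let $\cE^+$ be spanned by $\cJ^+$, the positive weights and the $e_i$. Let $\cE^-$ be spanned by $\cJ^-$, the negative weights and the $f_i$.
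\end{proof}

By Proposition \ref{prop:maslov}, the fields in $\cE^\pm$ satisfy $s'=U^\pm s$, where the $U^\pm$ are symmetric solutions of $U'+U^2+R_v=0$. The difference $D=U^+-U^-$ is invertible, and the Riccati equation gives
\begin{equation}\label{eq:lyap}
\la Ds,s\ra'=\pm|Ds|^2\qquad(s\in\cE^\pm).
\end{equation}
So $Q(s^++s^-)=\la Ds^+,s^+\ra-\la Ds^-,s^-\ra$ is a quadratic form on $\cJ$ whose derivative along the flow is positive definite. Such forms are a classical way to detect hyperbolicity (see \cite{Woj}). We only need the following consequence.

\begin{corollary}\label{cor:hyp}
Let $\mathcal B\subset\cJ$ be a smooth invariant subbundle over an open invariant subset of $F$. Then every continuous invariant section of $\mathcal B$ or of $\mathcal B^*$ vanishes.
\end{corollary}
\begin{proof}
For a section $s$ of $\mathcal B$, apply Lemma \ref{lem:rec} to $Q(s)$. Let $\ell$ be a nonzero invariant section of $\mathcal B^*$. Along an orbit, $Q|_{\mathcal B}$ degenerates at isolated times, and its positive index increases at each of them. So we can choose a recurrent $p$ with $\ell(p)\ne0$ and $Q|_{\mathcal B}$ nondegenerate at $p$. By recurrence the index is constant along the orbit of $p$, so $Q|_{\mathcal B}$ never degenerates there. The dual form, evaluated on $\ell$, is then strictly decreasing. This contradicts Lemma \ref{lem:rec}.
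\end{proof}

\begin{corollary}\label{cor:alpha}
In proving Theorem \ref{thm:local} we may assume that $\alpha=0$ on $F$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:id}, each $\alpha(w_i,w_j)'$ is an invariant section of $\cJ$, so it vanishes. The same lemma then gives $\rho=\alpha$ and $R_v\alpha=-4\alpha$. If $\alpha\not\equiv0$, there is thus a nonempty open invariant subset of $\cO$ on which every geodesic has a parallel eigenfield with eigenvalue $-4$. Rescale the metric and start again with this set and this eigenvalue. The sets obtained are nested, and $R_v$ has at most $n-1$ eigenvalues on $v^\perp$. So the process stops.
\end{proof}

\section{Local symmetry}

\subsection{Local homogeneity}
From now on $\alpha=0$. We also assume $N\ne0$, since otherwise $R_v=-1$ and we are done.

By Lemma \ref{lem:id}, $\II(u^H)=\II(u^V)=0$ for $u\in E$. So parallel transport along $L$ and the rotations of $L$ define vector fields on $F$. In particular $L(v_1)=L(v)$ for unit vectors $v_1\in L(v)$ near $v$, and hence $\hR(L,L)L=0$. These vector fields therefore span a Lie algebra
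$$\fh=\so(1,k+1)=\Lambda^2\R^{1,k+1}\supset\fs .$$
Its leaves consist of frames of totally geodesic submanifolds of dimension $k+1$ and curvature $-1$. Let $Y_0\in\fh$ be the generator of the flow. Let $Y_i^\pm\in\fh$ be the eigenvectors of $\mathrm{ad}\,Y_0$ which project to $w_i^H\pm w_i^V$. They generate $\fh$.

The normal variations of these submanifolds form an $\fh$-invariant distribution $\cN$, complementary to the leaves. It is identified with the subspace of $N$-valued fields in $\cJ$. As in \S\ref{ss:planes}, formula \eqref{eq:net} defines forms $\omega_\beta$ on $\cN$, now for all $\beta\in\fh$. Let $\vartheta:TF\to\fh$ be the projection along $\cN$. For a suitable invariant form on $\fh$ we have
\begin{equation}\label{eq:curv}
\omega_\beta=\la\beta,d\vartheta\ra|_{\cN}.
\end{equation}
Indeed, for $\beta=x\wedge v$ the form $\la\beta,\vartheta\ra$ is the pullback $\theta_0$ of the contact form of $T^1X$. The general case follows by moving along the leaf.

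Let $V_d$ be the irreducible $\fs$-module of dimension $d+1$.

\begin{proposition}\label{prop:model}
After shrinking $F$, every fibre of $\cN$ carries a representation of $\fh$ for which $\beta\mapsto\omega_\beta$ is equivariant. As an $\fs$-module, $\cN=V_d\otimes W$ with $W$ trivial and $d\in\{1,3\}$.

If $d=3$ and $k=1$, then $n=6$ and $F$ is locally $G/M$, where $G$ is split of type $G_2$ and
$$\fg=\fs\oplus\fm\oplus(V_3\otimes W),\qquad W=\R^2,\quad\fm=\mathfrak{sl}(W).$$
In this case the fields $\fh$ and the distribution $\cN$ are the left translates of $\fs$ and $V_3\otimes W$.
\end{proposition}
\begin{proof}
\emph{Step 1: a transitive algebra commuting with $\fh$.} The splitting
$$TF=\R Y_0\oplus\so(k)\oplus\R Y_1^+\oplus\R Y_1^-\oplus\cE^+\oplus\cE^-$$
gives a flow-invariant pseudo-Riemannian metric: take constant inner products on the first two summands, pair $Y_1^+$ with $Y_1^-$, and pair $\cE^+$ with $\cE^-$ by $\omega_0$. Let $\sigma$ consist of this metric, the distribution $\cN$, and the embeddings $\fh\to T_pF$ taken modulo the scalings $Y_i^\pm\mapsto\tau^{\pm1}Y_i^\pm$. The flow preserves $\sigma$.

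Let $f$ be a smooth flow-invariant function on an open invariant set. Then $df|_{\cN}=0$ by Corollary \ref{cor:hyp}, and $Y_i^\pm f=0$ by Lemma \ref{lem:rec}. So $df=0$. By Theorem \ref{thm:gromov}, after shrinking, the algebra $\hat\fg$ of local Killing fields of $\sigma$ is transitive.

A field $\eta\in\hat\fg$ satisfies $[\eta,Y]=c\,[Y_0,Y]$ for all $Y\in\fh$, where $c$ is a function. Since $cY_1^+$ preserves $\cN$, we have $dc|_{\cN}=0$. Applying $\mathrm{ad}\,\eta$ to $[Y_i^+,Y_i^-]\in\R Y_0$ gives $Y_i^\pm c=0$. So $c$ is constant, and $\hat\fg=\fg\oplus\R Y_0$, where $\fg$ is the centralizer of $\fh$ in $\hat\fg$.

If $\fg$ were not transitive on some open set, the conditions $\nu(\fg)=0$ and $\nu(Y_0)=1$ would define a closed invariant $1$-form on an open invariant set. By Lemma \ref{lem:rec} it would vanish on $Y_1^\pm$, and hence on their bracket. This is absurd, so $\fg$ is transitive.

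Fix $p$. Let $\fm\subset\fg$ be the isotropy algebra, and let $\fn\supset\fm$ consist of the fields tangent to the leaf of $p$. Evaluate $\vartheta$ and $\theta_0$ on $\fg$ at $p$. Since $\fg$ preserves $\vartheta$, we have $d\vartheta(\eta_1,\eta_2)=\vartheta([\eta_1,\eta_2])$. So $-\vartheta$ identifies $\fn/\fm$ with $\fh$, and $\vartheta:\fg\to\fh$ is $\fn$-equivariant. The kernel of $d\theta_0$ is $\R Y_0\oplus\so(k)$, so
\begin{equation}\label{eq:stab}
\{\eta\in\fg:\theta_0([\eta,\fg])=0\}=\{\eta\in\fn:\vartheta(\eta)\in\R Y_0\oplus\so(k)\}.
\end{equation}
By transitivity, $\fm$ contains no nonzero ideal of $\fg$.

\emph{Step 2: $\fg$ is semisimple.} Otherwise let $\fa$ be the last nonzero term of the derived series of its radical. If $\vartheta(\fa)=0$, then $\fa\subset\fm$ by \eqref{eq:stab}, which is impossible. So $\vartheta(\fa)=\fh$, because $\fh$ is simple. On the other hand, $\vartheta(\fa\cap\fn)$ is an abelian ideal of $\fh$, so it is zero. Being canonical, $\fa$ spans a flow-invariant distribution on an open invariant set. This distribution projects isomorphically onto a subbundle $\mathcal B\subset\cN$, and $\theta_0$ gives a nonzero invariant section of $\mathcal B^*$. This contradicts Corollary \ref{cor:hyp}.

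\emph{Step 3: the weights.} Let $B$ be the Killing form of $\fg$, and let $\fh'=(\ker\vartheta)^\perp$. As an $\fn$-module, $\fh'$ is isomorphic to $\fh$. So it is irreducible and commutes with $\fm$. Write $\theta_0=B(H,\cdot)$ with $H\in\fh'$. The centralizer of $H$ is \eqref{eq:stab}, so $H\in\fn$. Hence $\fh'$ is an ideal of $\fn$.

Suppose that $\fh'\subset\fm$. Then $\fh'$ is abelian. It is spanned by nilpotent elements, namely the conjugates, under a subalgebra of $\fn$ lifting $\fh$, of a vector of nonzero weight. So $H$ is nilpotent, and thus orthogonal to its centralizer. This contradicts $\theta_0(Y_0)=1$.

Therefore $\fn=\fh'\oplus\fm$, and we identify $\fh'$ with $\fh$. It acts on $\cN_p=\ker\vartheta/\fm$, and $\omega$ is equivariant by \eqref{eq:curv}. Let $h\in\fh'$ correspond to $Y_0$. The element $H$ lies in $\R h\oplus\so(k)$ and is orthogonal to $\so(k)$. Since $B$ is negative definite on $\so(k)$ and $h\perp\so(k)$, it is a multiple of $h$. So the centralizer of $h$ is $\R h\oplus\so(k)\oplus\fm$.

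In particular, $h$ has no zero eigenvalue on $\cN_p$. As $\cN_p$ is an $\fs$-module, all its eigenvalues there lie in $\frac12+\Z$. Also $\fg$ is simple: $\fh'$ is the only $\fh'$-submodule of $\fg$ isomorphic to $\fh$, so it lies in one simple ideal, and any other simple ideal lies in $\fm$.

A maximal split abelian subalgebra containing $h$ has the form $\R h\oplus\fa'$ with $\fa'\subset\fm$. So the $1$-eigenspace of $h$, which lies in $\fh'$ and has dimension $k$, is a restricted root space $\fg_\chi$, and $2h$ is the coroot of $\chi$. The eigenvalues of $2h$ on $\cN_p$ are odd Cartan integers, so they are $\pm1$ or $\pm3$. If $3$ does not occur, then $d=1$. If it does, the restricted root system is $G_2$ and $\chi$ is short. By the classification of real simple Lie algebras \cite{Kna}, $\fg$ is then the split or the complex Lie algebra of type $G_2$. Accordingly $k=1$ and $\cN_p=V_3\otimes\R^2$, or $k=2$ and $\cN_p=V_3\otimes\C^2$. The decomposition in the statement is the usual one of $G_2$ under a short root subalgebra.
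\end{proof}

\subsection{A holomorphic map on each plane}
Fix $p\in F$. Realize $\Sigma$ in the upper half-plane with coordinate $\zeta$, so that $\gamma(t)=ie^t$ and $\partial=\partial/\partial\zeta$ is proportional to $z=v-iw$. Extend all forms and metrics complex bilinearly. Realize $V_d$ as the polynomials of degree at most $d$ in a variable $\xi$, with its invariant skew form $(\cdot,\cdot)$.

The adjoint module occurs exactly once in $V_d\otimes V_d$, inside the symmetric part. So equivariance gives
\begin{equation}\label{eq:model}
\omega_\beta(m\otimes f,\,\tilde m\otimes\tilde f)=(\beta m,\tilde m)\,\Omega(f,\tilde f)\qquad(\beta\in\fs),
\end{equation}
for a symplectic form $\Omega$ on $W$.

At a point $\zeta$ we use the basis $m_j=(\xi-\zeta)^{d-j}(\xi-\bar\zeta)^j$. We have $(m_i,m_j)\ne0$ exactly when $i+j=d$. The infinitesimal rotation about $\zeta$ is diagonal and invertible in this basis. Let $\beta_+$ and $\beta_-$ be the elements $y\wedge\partial$ and $y\wedge\bar\partial$, where $y$ is the point with coordinate $\zeta$. They send $m_j$ to nonzero multiples of $m_{j+1}$ and $m_{j-1}$, with $m_{-1}=m_{d+1}=0$.

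Let $\ev:\cN_\C\to N_\C$ be evaluation at $\zeta$, and let $\Lambda_\zeta$ be its kernel. Write $\nabla_+=\nabla_\partial$ and $\nabla_-=\nabla_{\bar\partial}$. If $\zeta\mapsto s_\zeta\in\cN_\C$ is a smooth map, then $\partial s$ is its derivative in the fixed vector space $\cN_\C$, whereas $\nabla_\pm s$ is the covariant derivative of the field $s_\zeta$ at the point $\zeta$. For $s_\zeta\in\Lambda_\zeta$ we have
\begin{equation}\label{eq:ev}
\omega_{\beta_\pm}(s,\cdot)=\la\nabla_\pm s,\ev(\cdot)\ra,\qquad\ev(\partial s)=-\nabla_+s,\qquad\ev(\bar\partial s)=-\nabla_-s .
\end{equation}

\begin{lemma}\label{lem:phi}
Let $\varphi(\zeta)=\{f\in W_\C:m_0f\in\Lambda_\zeta\}$. Then $i\Omega(f,\bar f)$ is definite on $\varphi$, we have $W_\C=\varphi\oplus\bar\varphi$, and $\varphi$ is holomorphic in $\zeta$. Moreover $\Lambda=\Lambda^+\oplus\overline{\Lambda^+}$, where $\Lambda^+=m_0\varphi$ if $d=1$. If $d=3$, then $\Lambda^+$ is spanned by $m_0\varphi$ and by vectors $m_2f+m_0g(f)$, where $f$ ranges over $\varphi$.
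\end{lemma}
\begin{proof}
It is enough to argue at the base point. The space $\Lambda$ is Lagrangian for $\omega_{x\wedge v}$ and $\omega_{x\wedge w}$. So it is invariant under $(x\wedge v)^{-1}(x\wedge w)\otimes1$. The two generalized eigenspaces of this operator are spanned by the $m_jW_\C$ with $j$ even and with $j$ odd, and they are conjugate. Let $\Lambda^+$ be the even part of $\Lambda$. It has dimension $\frac14(d+1)\dim W$, and it is invariant under $\beta_+^{-1}\beta_-$.

Differentiating \eqref{eq:net} for $x(t)\wedge w$ at $t=0$ gives
$$\omega_{v\wedge w}(s_1,s_2)=\la\nabla_ws_1,\nabla_vs_2\ra-\la\nabla_vs_1,\nabla_ws_2\ra\qquad(s_1,s_2\in\Lambda).$$
If $s=m_0f\in\Lambda$, then $\nabla_-s=0$ by \eqref{eq:ev}, that is, $\nabla_ws=i\nabla_vs$. Taking $s_1=s$ and $s_2=\bar s$, we find a constant $c\ne0$ with
\begin{equation}\label{eq:pos}
|\nabla_vs|^2=c\,i\Omega(f,\bar f).
\end{equation}
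So $i\Omega(f,\bar f)$ is definite on $\varphi$, and has the opposite sign on $\bar\varphi$. Hence $\varphi\cap\bar\varphi=0$ and $\dim\varphi\le\frac12\dim W$. If $d=3$ and $m_2f+m_0g\in\Lambda^+$, then applying $\beta_+^{-1}\beta_-$ shows that $f\in\varphi$. Counting dimensions gives $\dim\varphi=\frac12\dim W$ and the description of $\Lambda^+$.

Finally, let $f$ be a smooth section of $\varphi$. By \eqref{eq:ev}, $m_0\bar\partial f=\bar\partial(m_0f)$ lies in $\Lambda$. So $\bar\partial f\in\varphi$.
\end{proof}

\begin{lemma}\label{lem:crit}
If $\varphi$ is constant and $\Lambda^+=\bigoplus_{j\ \mathrm{even}}m_j\varphi$ on $\Sigma$, then $R_v$ is parallel along $\gamma$.
\end{lemma}
\begin{proof}
The operator $h=\frac d2-\xi\frac{d}{d\xi}$ satisfies $\Lambda_{\gamma(t)}=e^{th}\Lambda_{\gamma(0)}$. It exchanges the even and odd $m_j$, so $h^2$ preserves $\Lambda_{\gamma(0)}$. Take $s\in\Lambda_{\gamma(0)}$ with $h^2s=\lambda^2s$, and write $s=s_++s_-$ with $hs_\pm=\pm\lambda s_\pm$. Note that $\lambda\neq0$. Along $\gamma$ we have $e^{\lambda t}s_+(t)+e^{-\lambda t}s_-(t)=0$. Thus $s_+$ and $e^{2\lambda t}s_+$ are both Jacobi fields, which forces $s_+'=-\lambda s_+$. So $s$ is $\sinh(\lambda t)$ times a parallel field, on which $R_v=-\lambda^2$. These parallel fields span $N$.
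\end{proof}

\subsection{The three cases}
We repeatedly use polarization, as in \cite{Cal}: a function of two points which is holomorphic in the first, antiholomorphic in the second and zero on the diagonal vanishes identically.

\begin{proposition}\label{prop:k2}
If $k\ge2$, then the hypotheses of Lemma \ref{lem:crit} hold.
\end{proposition}
\begin{proof}
The map $y\mapsto\omega_{y\wedge w_2}$ is $\fs$-equivariant on $\R^{1,2}\simeq\fs$. So it has the form \eqref{eq:model}, with another skew form $\Omega_2$. This form is nondegenerate, because $x\wedge w_2$ is conjugate to $x\wedge v$ in $\fh$. For $y\in\Sigma$, the space $\Lambda$ at $y$ is isotropic for $\omega_{y\wedge w_2}$, and $y$ corresponds in $\fs$ to the rotation about $y$.

Pairing $m_0\varphi$ with its conjugate gives $\Omega_2(\varphi(\zeta),\overline{\varphi(\zeta)})=0$. By polarization, $\Omega_2(\varphi(\zeta),\overline{\varphi(\zeta_0)})=0$ for a fixed $\zeta_0$. So $\varphi(\zeta)$ is the $\Omega_2$-orthogonal of $\overline{\varphi(\zeta_0)}$, and is constant. If $d=3$, pairing $m_2f+m_0g$ with $m_3\bar\varphi$ gives $\Omega_2(g,\bar\varphi)=0$. So $g\in\varphi$.
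\end{proof}

When $k=1$, the vector $w$ is locally a smooth function of $v$, and we have to compare different planes through the same point.

\begin{proposition}\label{prop:k1}
If $k=1$ and $d=1$, then $\varphi$ is constant.
\end{proposition}
\begin{proof}
We regard elements of $\cN_\C$ as $W_\C$-valued polynomials $q(\xi)$. Let $\pi^+$ and $\pi^-$ be the projections onto $\varphi$ and $\bar\varphi$. Put $\delta=\zeta-\bar\zeta$, and define $P:\varphi\to\bar\varphi$ by $Pf=\delta\,\pi^-\partial f$. It suffices to prove that $P=0$ at a dense set of frames. So we may work on an open set on which the finitely many ranks which occur below are constant.

Identify $N_\C$ with $\varphi\oplus\bar\varphi$ by $\ev(q)=(\pi^+q(\zeta),\pi^-q(\bar\zeta))$. If $f$ is a section of $\varphi$ and $s=(\xi-\zeta)f$, then
\begin{equation}\label{eq:ds}
\ev(\partial s)=-(f,Pf),\qquad\ev(\partial^2s)=-(2\pi^+\partial f,\ 2\pi^-\partial f+\delta\,\pi^-\partial^2f).
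\end{equation}
So $N^+=\nabla_+\Lambda$ is the graph of $P$. The kernel of $\omega_{\beta_+}$ is $(\xi-\bar\zeta)W_\C$, and its image under $\ev$ is $\varphi\oplus0$. By \eqref{eq:ev} and a dimension count,
\begin{equation}\label{eq:perp}
(N^+)^\perp=\varphi\oplus0 .
\end{equation}

\emph{Step 1: linear sections of $\varphi$.} Let $\cL$ be the space of $q\in\cN_\C$ with $q(\zeta)\in\varphi(\zeta)$ for all $\zeta\in\Sigma$. We claim that both coefficients of every $q\in\cL$ lie in every $\varphi(\zeta)$.

The subspaces $(\xi-c)W$ are the kernels of the forms $\omega_\beta$ with $\beta$ null, so the tensor decomposition of $\cN$ is intrinsic. Hence $\cL$ is flow-invariant. It is defined by Taylor coefficients which depend smoothly on the frame, so it is a smooth subbundle over an open dense invariant set.

The subspaces $\xi W$ and $W$ are transverse invariant Lagrangian subbundles. A real element of $\Lambda_{ie^t}$ has components $\xi(f+\bar f)$ and $-ie^t(f-\bar f)$ with $f\in\varphi$. Their $\omega_0$-product is a nonzero multiple of $i\Omega(f,\bar f)$. So the operator $D$ of \eqref{eq:lyap} for this pair is definite. It gives norms on $\xi W$ and $W$, one strictly increasing and the other strictly decreasing along the flow.

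The bundle $\cL/((\cL\cap\xi W_\C)\oplus(\cL\cap W_\C))$ is a subquotient of both $\xi W_\C$ and $W_\C$, so it inherits both norms. If it were nonzero, the ratio of the two volume forms would contradict Lemma \ref{lem:rec}. So both terms of $q$ belong to $\cL$, which proves the claim.

\emph{Step 2: polarization in a tangent space.} For $x\in X$, let $Z_x\subset T_xX\otimes\C$ be the local cone formed by the positive multiples of the null vectors $z=v-iw(v)$. Its tangent space at $z$ is $T=\C z\oplus N^+$. So $Z_x$ is a complex submanifold. Since taking real parts is a local diffeomorphism from $Z_x$ to $T_xX$, we have $T\oplus\bar T=T_xX\otimes\C$. Let $S_x$ be the linear span of $Z_x$.

Differentiating the family $Z_x$ covariantly in a direction $y$ gives a holomorphic normal field $\Phi_y$ on $Z_x$. Extend it complex linearly in $y$. For $s\in\cN_\C$ we have
\begin{equation}\label{eq:Phi}
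\nabla_zs\equiv\Phi_{s(x)}(z)\pmod T .
\end{equation}
Since $\Sigma$ is totally geodesic, $\Phi_z(z)=\Phi_{\bar z}(z)=0$. By polarization, $\Phi_{\bar z_1}(z)=0$ for all $z,z_1\in Z_x$. Thus $\Phi_y=0$ for all $y\in\bar S$. In particular $\nabla_{\bar z}S\subset S$, and so $\nabla_z\bar S\subset\bar S$.

Along $\Sigma$, let $U\subset N^+$ be the intersection of $N^+$ with the orthogonal projection of $\bar S$ to $N_\C$. Then $\Phi_y(z)=0$ for $y\in U$. Write $U=\{(f,Pf):f\in\varphi_U\}$.

\emph{Step 3: $P$ vanishes on $\varphi_U$.} Let $f$ be a section of $\varphi_U$. Put $s=(\xi-\zeta)f$, and let $u=\nabla_+s=-\ev(\partial s)$, a section of $U$. The field $s_\zeta$ vanishes at $\zeta$, so by the Jacobi equation its Hessian vanishes there. Hence $\nabla_\partial u=\nabla_+(\partial s)+\Gamma u$, where $\nabla_\partial\partial=\Gamma\partial$. By \eqref{eq:Phi}, $\nabla_+(\partial s)\in N^+$. By Step 2 we conclude that $\nabla_\partial u\in U$. Differentiating $\ev(\partial s)=-u$ now gives
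$$\ev(\partial^2s)=-\nabla_\partial u-\nabla_+(\partial s)\in U .$$
Write $\partial f=f_1+Pf/\delta$ with $f_1\in\varphi$, and recall that $\partial$ preserves sections of $\bar\varphi$. By \eqref{eq:ds}, the last relation says that
$$f_1\in\varphi_U\qquad\text{and}\qquad\partial(Pf)=Pf_1-Pf/\delta .$$
Put $q_f=(\xi-\bar\zeta)f+(\xi-\zeta)Pf$. These formulas give $\partial q_f=q_{f_1}$. So the $q_f$ form an antiholomorphic family of subspaces of $\cN_\C$. Since $q_f(\zeta)=\delta f\in\varphi(\zeta)$, polarization gives $q_f\in\cL$. By Step 1, the vector $q_f(\bar\zeta)=-\delta Pf$ lies in $\varphi\cap\bar\varphi=0$.

\emph{Step 4: the cone is linear.} By Step 3 and \eqref{eq:perp}, $U$ is orthogonal to $N^+$. Hence $T_0=T\cap\bar S$ is orthogonal to $T$. This holds at every $z$ in an open subset of $Z_x$.

The space $C=S\cap\bar S$ is defined over $\R$ and does not depend on $z$. Since $T\subset S$, we have $C=T_0\oplus\bar T_0$. So $T_0$ is a maximal isotropic subspace of $C$, and the orthogonal projection $\pi_C$ maps $T$ onto $T_0$. Let $y=\pi_Cz$, and use holomorphic coordinates on $Z_x$. Differentiating $\la y_i,y_j\ra=0$ shows that $\la y_{ij},y_l\ra$ is symmetric in $i,j$ and skew in $j,l$, so it vanishes. Hence $y_{ij}\in T_0$, and $T_0$ is independent of $z$. As $z\in T$, we get $C=\pi_CS\subset T_0$. So $C=0$.

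It follows that $\dim S\le n/2$, so $Z_x$ is open in $S=T$, and $T$ is isotropic. Then $N^+=(N^+)^\perp$, and \eqref{eq:perp} gives $P=0$.
\end{proof}

For the last case we use a principle from the classical theory of line congruences: if only one member of a family of linear spaces passes through a general point, then the focal points of the family lie in codimension two.

\begin{proposition}\label{prop:G2}
The case $k=1$, $d=3$ does not occur.
\end{proposition}
\begin{proof}
Fix a footpoint $x$, and let $F_x$ be a small open piece of the fibre of $F$ over $x$. Write $T_xX\otimes\C=\C^6$. The tangent space of $F_x$ is spanned by the rotation of $(v,w)$ and the real points of $\Lambda$. For $f\in\varphi$ put $e_1=m_0f$ and $e_2=m_2f+m_0g(f)$, and let $u=\nabla_ze_1$. By \eqref{eq:ev},
\begin{equation}\label{eq:jordan}
\nabla_{\bar z}e_1=0,\qquad\nabla_{\bar z}e_2\in\C^*u,\qquad\dim\nabla_z\Lambda=3 .
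\end{equation}
Put $\Pi=\Span(z,u)$ and $U=\Pi\oplus\bar\Pi\subset\C^6$.

\emph{Step 1: $\Pi$ depends on only two parameters.} Lift $F_x$ to $G$ in such a way that $\varphi$, at the base point of each plane, is a fixed line $\C f$. This is possible because $M$ is transitive on the lines on which $i\Omega(f,\bar f)$ has a given sign. Let $\mathfrak t\subset\fs\oplus\fm$ be the compact Cartan subalgebra fixing the base point and this line. The Maurer--Cartan form pulls back to
$$\tau+\big(\psi Y+\epsilon_1e_1+\epsilon_2e_2+\text{conjugate}\big),$$
where $\tau$ has values in $\mathfrak t$, and $Y\in\fm_\C$ is the root vector with $Yf=\bar f$. The coefficients of $m_2\bar f$ and $m_2f$ in the structure equation give $\psi\wedge\epsilon_2=0$ and $d\epsilon_2\equiv0$ modulo $\epsilon_2$. So $\epsilon_2=0$ defines a foliation of $F_x$, whose local leaf space $B$ is a Riemann surface. On the leaves, $\psi=0$.

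Let $\lambda$ and $\chi$ be the roots of $e_1$ and $x\wedge z$ with respect to $\mathfrak t$. Then $\lambda$ is long, $\chi$ is short and $\lambda+\chi$ is a root. So $\chi(\lambda^\vee)=-1$. On a leaf we have
$$d\tau\in\C\lambda^\vee\,\epsilon_1\wedge\bar\epsilon_1,\qquad d\epsilon_1=-\lambda(\tau)\wedge\epsilon_1,\qquad dz=\chi(\tau)z+\epsilon_1u ,$$
and $|u|$ is constant by \eqref{eq:pos}. From $d(dz)=0$ we find that the connection form of $u$ is $(\chi+\lambda)(\tau)$. We also find that the part of $du$ which is Hermitian-orthogonal to $\Pi$ has the form $\epsilon_1u_1$. The curvature of $\det\Pi$ is therefore a nonzero multiple of $|u_1|^2\epsilon_1\wedge\bar\epsilon_1$. But it also equals $(2\chi+\lambda)(d\tau)=0$. So $u_1=0$, and $\Pi$ is constant on each leaf.

Thus $\Pi$ and $U$ are functions on $B$. The lines $\C z$ fill an open subset of $\mathbb P\Pi$, so $\Pi$ consists of null vectors. By \eqref{eq:jordan}, the antiholomorphic derivative of $\Pi$ along $B$ takes values in $U$. Let $\Delta:\Pi\to\C^6/U$ be its holomorphic derivative. The map $U$ is an immersion of $B$, since the vectors $v\in U$ fill an open subset of the unit sphere.

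\emph{Step 2: $U$ is a rational function of $v$.} On a plane $\Sigma$, choose $f$ locally holomorphic, and take $g(f)=\phi f_*$ with $\phi$ a function and $f_*\notin\varphi$ a constant vector. By \eqref{eq:ev}, we have $\bar\partial e_2-c\,\partial e_1\in\Lambda$, where $c(\zeta)$ is the real analytic function defined by $\beta_-m_2=c\,\beta_+m_0$. Since $m_0f_*\notin\Lambda$, this expresses $\bar\partial\phi$ as a real analytic function of $(\zeta,\phi)$. By elliptic regularity $\phi$ is real analytic, and hence so is $\Lambda_\zeta$.

By \eqref{eq:net} and \eqref{eq:ev}, $\omega_0$ and $\Lambda_{\gamma(t)}$ determine the metric on $N=\cN/\Lambda$ along $\gamma$. They also determine the connection, through $2\la s_1',s_2\ra=\omega_0(s_1,s_2)+\la s_1,s_2\ra'$. So $R_{\dot\gamma}$ is real analytic in a parallel frame. Consequently, for $v$ in our open set, $L(v)$ is the common kernel of the operators $(\nabla^j_{v,\dots,v}\hR)(\cdot,v)v$, $j\ge0$. These are polynomial in $v$, so $L(v)$ is rational in $v$.

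Let $A_w:N\to N$ be the map $y\mapsto\II(y^V)w$. Its square does not depend on the sign of $w$, and is rational in $v$. On $\Lambda$ we have $A_w\nabla_v=\nabla_w$, so by \eqref{eq:jordan} the image of $A_w^2+1$ is $\Span(u,\bar u)$. Hence $U$ extends to a rational map from $\mathbb P^5$ to the complex Grassmannian.

\emph{Step 3: the contradiction.} The closure of the image of this map is an irreducible surface $\mathfrak B$, in which $B$ is Zariski dense. Let
$$\mathfrak I=\{(U,[y]):U\in\mathfrak B,\ y\in U\}.$$
This is an irreducible fivefold, and the projection $\pi:\mathfrak I\to\mathbb P^5$ has a rational section. So $\pi$ is birational. By Zariski's main theorem, its critical values lie in a subvariety of dimension at most $3$.

Over a general point of $B$, a vector $z_1+\bar z_2$ with $z_1,z_2\in\Pi$ is critical exactly when
\begin{equation}\label{eq:focal}
\det(\Delta z_1,\overline{\Delta z_2})=0 .
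\end{equation}
The left side is a nonzero bilinear form on $\Pi\times\bar\Pi$. So every irreducible component of this quadric contains $\mathbb P\Pi$ or $\mathbb P\bar\Pi$.

Let $\mathfrak D$ be a component of the critical divisor which dominates $\mathfrak B$. Then $\mathfrak D$ contains all the lines $\mathbb P\Pi$, or all the lines $\mathbb P\bar\Pi$, over some open subset of $B$. By the last relation in \eqref{eq:jordan}, the union of these lines has Zariski closure of dimension at least $3$, and it lies in the null quadric. The closure of $\pi(\mathfrak D)$ is irreducible of dimension at most $3$. So it lies in the null quadric too.

Hence, over a general point of $B$, every solution of \eqref{eq:focal} is a null vector. But $\Delta$ is a linear map between complex planes, so it has a kernel or is onto. In either case there is $z_1\ne0$ with $\Delta z_1$ real. Then $z_1+\bar z_1$ is a nonzero real solution of \eqref{eq:focal}, and it is not null.
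\end{proof}

\subsection{Rank rigidity and Lyapunov exponents}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Corollary \ref{cor:alpha} we may assume that $\alpha=0$. If $N=0$ there is nothing to prove. Otherwise Proposition \ref{prop:model} applies, and Propositions \ref{prop:k2}, \ref{prop:k1} and \ref{prop:G2} show that the hypotheses of Lemma \ref{lem:crit} hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $n=2$, then $K=-1$. Let $n\ge3$. The vectors along whose geodesic the Jacobi operator is parallel form a closed invariant set. By Theorem \ref{thm:local} its complement is empty. So $(\nabla_vR)(\cdot,v)v=0$ for all $v$, which is equivalent to $\nabla R=0$ (see \cite[Chapter 2]{Bes}).

On a maximal flat of a symmetric space, the eigenvalues of $R_v$ have the form $\pm\ell(v)^2$ for finitely many linear forms $\ell$. One of them equals $-1$ for each unit vector $v$. Since a sphere of positive dimension is not covered by finitely many affine hyperplanes, the flat is a line. So the rank is one, and the curvature is negative.
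\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The reduction to Theorem \ref{thm1} is essentially that of \cite{Con1,Cst}. Unstable Jacobi fields satisfy $J'=UJ$, where $U$ is continuous, symmetric and $a\le U\le b$. Let $c\in\{a,b\}$ be an exponent of $\mu$. By Oseledets' theorem, the projectivized unstable bundle carries an invariant probability measure over $\mu$ for which $\la UJ,J\ra/|J|^2$ has mean $c$. Since $c$ is an extreme value, $UJ=cJ$ along almost every orbit. Then $e^{-ct}J$ is parallel, and $R_vJ=-c^2J$.

The set of vectors admitting such a parallel field is closed, so it contains the support of $\mu$. Hence a rescaling of $X$ has higher hyperbolic rank. The flow is nonwandering by Poincar\'e's recurrence theorem, and Theorem \ref{thm1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By \cite[Theorem 1.1 and Corollary 1.3]{Riq}, Ruelle's inequality holds for every invariant probability measure, with equality only for the normalized Liouville measure of a manifold of finite volume. So $\mu$ has full support. Almost all its ergodic components also give equality, so $\mu$ is ergodic. Now apply Theorem \ref{thm2}.
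\end{proof}

\subsection{Further comments}
When $K\ge-1$ or $K\le-1$, hyperbolic rank is often defined by a weaker condition: every geodesic carries a nonzero normal Jacobi field $J$ which makes sectional curvature $-1$ with it for $t\ge0$. For nonwandering flows this is equivalent to our definition. Indeed, extremality gives $R_{\dot\gamma}J=-J$, so $J=e^ty_1+e^{-t}y_2$ with $y_1,y_2$ parallel. Normalizing $J$ at return times gives, in the limit, a parallel eigenfield along every recurrent geodesic, and then along every geodesic by density. So Theorem \ref{thm1} contains the conjecture of \cite{CNS}. It also extends Hamenst\"adt's theorem to noncompact manifolds, with no lower curvature bound.

When $-1$ is not extremal, a field may make sectional curvature $-1$ with a geodesic without being an eigenfield of the Jacobi operator. We make no claim about this weaker condition.

Finally, no invariant measure was used in the proof of Theorem \ref{thm1}. It therefore applies in infinite volume too, for instance to every pinched negatively curved manifold whose limit set is the whole sphere at infinity.

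\begin{thebibliography}{CNS2}

\bibitem[Arn]{Arn} V. I. Arnold, \emph{Characteristic class entering in quantization conditions}, Funct. Anal. Appl. \textbf{1} (1967).

\bibitem[Bal]{Bal} W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985).

\bibitem[Ben]{Ben} Y. Benoist, \emph{Orbites des structures rigides (d'apr\`es M. Gromov)}, in Integrable systems and foliations, Progr. Math. \textbf{145}, Birkh\"auser, 1997.

\bibitem[BFL]{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[Bes]{Bes} A. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[BS]{BS} K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987).

\bibitem[Cal]{Cal} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. \textbf{58} (1953).

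\bibitem[Co1]{Con1} C. Connell, \emph{Minimal Lyapunov exponents, quasiconformal structures, and rigidity of non-positively curved manifolds}, Ergodic Theory Dynam. Systems \textbf{23} (2003).

\bibitem[Co2]{Con2} C. Connell, \emph{A characterization of homogeneous spaces with positive hyperbolic rank}, Geom. Dedicata \textbf{93} (2002).

\bibitem[CNS]{CNS} C. Connell, T. Nguyen and R. Spatzier, \emph{Hyperbolic rank rigidity for manifolds of $\frac14$-pinched negative curvature}, arXiv:1705.02437.

\bibitem[CNS2]{CNS2} C. Connell, T. Nguyen and R. Spatzier, \emph{Carnot metrics, dynamics and local rigidity}, arXiv:2104.11990.

\bibitem[Cst]{Cst} D. Constantine, \emph{2-frame flow dynamics and hyperbolic rank rigidity in nonpositive curvature}, arXiv:0705.1853.

\bibitem[Gro]{Gro} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle, Travaux en Cours \textbf{33}, Hermann, 1988.

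\bibitem[Ham]{Ham} U. Hamenst\"adt, \emph{A geometric characterization of negatively curved locally symmetric spaces}, J. Differential Geom. \textbf{34} (1991).

\bibitem[Kna]{Kna} A. Knapp, \emph{Lie groups beyond an introduction}, second edition, Birkh\"auser, 2002.

\bibitem[Lin]{Lin} S. Lin, \emph{Curvature free rigidity for higher rank three-manifolds}, Indiana Univ. Math. J. \textbf{67} (2018).

\bibitem[Ngu]{Ngu} T. Nguyen (joint work with C. Connell and R. Spatzier), \emph{Sub-Riemannian dynamics and local rigidity of higher hyperbolic rank}, slides, Midwest Dynamics and Group Actions Seminar, March 2021.

\bibitem[Riq]{Riq} F. Riquelme, \emph{Ruelle's inequality in negative curvature}, arXiv:1601.02843.

\bibitem[Rue]{Rue} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. \textbf{9} (1978).

\bibitem[Sch]{Sch} W. Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.

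\bibitem[Woj]{Woj} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{5} (1985).

\end{thebibliography}

\end{document}
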